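# Quasi-projectivity of Shimura varieties mod $p$ with non-minuscule bounds

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** The perfect special fibre of a Shimura variety of Hodge type is the fibre product of an Igusa stack with a stack of local shtukas bounded by a minuscule cocharacter. We prove that this fibre product remains the perfection of a quasi-projective scheme when the minuscule bound is replaced by an arbitrary one. This holds for every prime $p$ and every parahoric level, and the scheme is projective if the Shimura variety is compact. The ample line bundle is the Witt vector determinant of Frobenius. The main tools are height inequalities for lattices in $F$-isocrystals and a quotient theorem for proper equivalence relations.

## §1. Introduction

Let $p$ be a prime and let $k$ be an algebraic closure of $\mathbb F_p$. Let $W(\cdot)$ denote Witt vectors, let $\sigma$ denote Frobenius, and let $\breve{\mathbb Q}_p:=W(k)[1/p]$. Stacks are taken on perfect $k$-schemes with the $v$-topology of [1].

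A *variety* is the perfection of a separated $k$-scheme of finite type, called a model of it. It may be reducible. A *curve* is the perfection of a smooth connected curve, and a *point* is a $k$-valued point unless we say otherwise. The words proper, finite, (quasi-)projective, ample, nef and big refer to models. Degrees are computed on a fixed model.

### 1.1. $F$-lattices

An *$F$-lattice* over a perfect scheme $T$ is a finite locally free $W(\mathcal O_T)$-module $\Lambda$ with an isomorphism $F:\sigma^*\Lambda[1/p]\to\Lambda[1/p]$. We call $N:=\Lambda[1/p]$ its isocrystal. A *lattice* in $N$ is a finite locally free submodule $\Lambda'$ with $\Lambda'[1/p]=N$. It need not be stable under $F$. For instance, $F\Lambda:=F(\sigma^*\Lambda)$ is a lattice.

By [1, Thm. 5.7], two lattices in $N$ have a relative determinant $[\Lambda:\Lambda']$, which is a line bundle on $T$. It is functorial, commutes with base change, and satisfies $[\Lambda:\Lambda']\otimes[\Lambda':\Lambda'']\simeq[\Lambda:\Lambda'']$. If $p\Lambda\subseteq\Lambda'\subseteq\Lambda$, then $\Lambda/\Lambda'$ is a vector bundle and $[\Lambda:\Lambda']=\det(\Lambda/\Lambda')$. We put
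$$\lambda(\Lambda):=[\Lambda:F\Lambda].$$

### 1.2. Shimura varieties with arbitrary bounds

Let $G$ be a connected reductive group over $\mathbb Q_p$, with a faithful representation $\rho:G\hookrightarrow \mathrm{GL}(V)$. Let $LG(R):=G(W(R)[1/p])$. The stack $\mathrm{Isoc}_G$ of $G$-isocrystals is the quotient of $LG$ by $\sigma$-conjugation.

For a parahoric model $\mathcal P$ of $G$, let $L^+\mathcal P(R):=\mathcal P(W(R))$. The flag space $\mathrm{Fl}_{\mathcal P}:=LG/L^+\mathcal P$ is an increasing union of projective varieties [1, Sect. 9]. A *bound* is a closed subset $\Omega\subseteq LG$ which is a finite union of $L^+\mathcal P$-double cosets. Its quotient by $\sigma$-conjugation under $L^+\mathcal P$ is the stack $\mathrm{Sht}_{\mathcal P,\Omega}$ of shtukas bounded by $\Omega$.

**1.2.1. Igusa data.** Fix $n\ge3$ prime to $p$. Let $\mathcal A_g$ be the perfection of the moduli scheme over $k$ of principally polarized abelian $g$-folds with level $n$ structure. Let $M$ be the contravariant Dieudonné module of the universal abelian scheme $A$. A *$p$-quasi-isogeny* is an invertible element of $\mathrm{Hom}\otimes\mathbb Z[1/p]$.

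An *Igusa datum* consists of a stack $\mathrm{Igs}\to\mathrm{Isoc}_G$ and a parahoric model $\mathcal G$ with a bound $\Omega_0$, subject to three conditions.

**(i)** The stack $S:=\mathrm{Igs}\times_{\mathrm{Isoc}_G}\mathrm{Sht}_{\mathcal G,\Omega_0}$ is a variety, and $S\to\mathrm{Igs}$ is a $v$-cover.

**(ii)** There is a finite morphism $S\to\mathcal A_g$. The pull back of $M$ is identified with the $F$-lattice obtained from the $\mathcal G$-shtuka on $S$ and a $\mathcal G$-stable lattice in $V$.

**(iii)** Let $x_1,x_2\in S(T)$. An isomorphism between their images in $\mathrm{Igs}(T)$ acts on $M[1/p]$ through a $p$-quasi-isogeny between $A_{x_1}$ and $A_{x_2}$. This quasi-isogeny respects the level structures, and it respects the polarizations up to a power of $p$.

Every Shimura datum of Hodge type, with small enough level away from $p$, gives an Igusa datum in which $S$ is the perfect special fibre and $\Omega_0$ is the admissible locus of the Hodge cocharacter. This is the fibre product theorem of Daniels, van Hoften, Kim and Zhang [2], in its form for perfect special fibres. See [18, Sect. 7] for hyperspecial level. We use only (i) to (iii).

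**1.2.2. The space $X$ and its line bundle.** Fix an Igusa datum. For any parahoric model $\mathcal P$ and any bound $\Omega$, let
$$X:=\mathrm{Igs}\times_{\mathrm{Isoc}_G}\mathrm{Sht}_{\mathcal P,\Omega}.$$
This is the analogue over $\mathbb Q$ of a special fibre of a moduli space of global shtukas.

Choose lattices $V_1,\dots,V_r$ in $V\otimes\breve{\mathbb Q}_p$, with repetitions allowed, whose common stabilizer in $G(\breve{\mathbb Q}_p)$ contains $\mathcal P(W(k))$ with finite index. Such lattices exist because the extended building of $G$ embeds equivariantly into that of $\mathrm{GL}(V)$ [10, Thm. 2.2.1]. Twisting them by the universal $\mathcal P$-shtuka gives $F$-lattices $\Lambda_1,\dots,\Lambda_r$ over $X$. Let
$$L:=\lambda(\Lambda_1)\otimes\cdots\otimes\lambda(\Lambda_r).$$

Our goal is to prove the following two theorems.

### 1.3. Basic Theorem A

*The stack $X$ is a quasi-projective variety, and $L$ is ample on it. If $S$ is proper, then $X$ is projective.*

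### 1.4. Basic Theorem B

*The finitely many Ekedahl–Kottwitz–Oort–Rapoport strata of $X$ (see §8) are quasi-affine.*

### 1.5. On literature

The expectation that non-minuscule cocharacters should define varieties mod $p$, although they define no Shimura varieties, comes from the work of Xiao and Zhu [18]. The local counterpart of Basic Theorem A is the projectivity of the Witt vector affine Grassmannian. Zhu [20] represented its bounded parts by algebraic spaces, and Bhatt and Scholze [1] proved that they are projective.

Globally, quasi-projectivity is clear when $X$ can be identified with the special fibre of a Shimura variety. See [2], and see [18] and [5] for comparisons between different Shimura data. Such identifications concern minuscule bounds. For a general bound the $\Lambda_i$ are not Dieudonné modules, so they do not define a map from $X$ to a Siegel variety. We know of no earlier proof that $X$ is a scheme in this generality.

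As in [1], sections are produced by Keel's method [8]. Lemma 2.2 is his lifting argument written for perfect schemes. The bundle $\lambda(\Lambda)$ is a crystalline form of the Griffiths bundle, whose version for $G$-zips is studied in [4]. Basic Theorem B extends the quasi-affineness results of Oort [13] and of Shen, Yu and Zhang [16].

### 1.6. On contents and proofs

Section 2 contains two lemmas on perfect varieties. Section 3 shows that a proper equivalence relation has a quasi-projective quotient if it preserves a nef line bundle which is big on all multisections.

Section 4 proves that the degree of $\lambda(\Lambda)$ on a projective curve is non-negative and submodular in $\Lambda$. It follows that this degree controls the degree attached to the Dieudonné module generated by $\Lambda$. Section 5 extends the lattices to toroidal compactifications.

Section 6 writes $X$ as a quotient by a proper equivalence relation. Section 7 proves the required bigness and deduces Basic Theorem A. Section 8 proves Basic Theorem B.

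### 1.7. Examples and scope

**(a)** For the Siegel datum at hyperspecial level, $X$ classifies polarized abelian varieties with level structure up to $p$-quasi-isogeny, together with a lattice in the isocrystal. The lattice is self-dual up to a scalar, and its Hodge polygon has an arbitrary prescribed bound.

**(b)** Take a unitary datum with $G=\mathbb G_m\times\mathrm{Res}_{\mathbb Q_{p^d}/\mathbb Q_p}\mathrm{GL}_m$ and dominant Hodge cocharacter $(\mu_1,\dots,\mu_d)$ on the second factor. The cocharacter $(\mu_1+\dots+\mu_d,0,\dots,0)$ is in general not minuscule, but it allows the same $G$-isocrystals. Basic Theorem A attaches a quasi-projective variety to it.

By its definition, $X$ involves only the $G$-isocrystals that occur on $S$. We do not address the conjecture, mentioned in [2], that $\mathrm{Igs}$ extends over further Newton strata.

## §2. Complements on perfect varieties

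**Lemma 2.1.** *Let $\pi:P\to Y$ be a proper morphism of varieties.*

**(a)** *Suppose $\pi$ is surjective, and let $\mathcal L$ be a line bundle on $Y$. If the value of a section of $\pi^*\mathcal L$ at each point depends only on the image of that point, then the section descends to $Y$. In particular, sections on two closed subsets glue if they agree on the intersection.*

**(b)** *If $\pi$ is injective on points, then it is a closed immersion.*

**Proof:** The scheme $P\times_YP$ is perfect, hence reduced, and its points are dense. So in (a) the two pull backs of the section agree, and $v$-descent applies [1, Thm. 4.1]. In (b), $\pi$ is a universal homeomorphism onto its image. Between perfect schemes such a map is an isomorphism [1, Lemma 3.8]. $\square$

**Lemma 2.2.** *Let $\mathcal L$ be a nef and big line bundle on an irreducible projective variety $Y$. There is a closed subset $E\subsetneq Y$ such that $H^0(Y,\mathcal L^m)\to H^0(T,\mathcal L^m)$ is onto for all closed $T\supseteq E$ and all $m\ge1$.*

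**Proof:** By Kodaira's lemma, $\mathcal L^a=H(E)$ with $a\ge1$, $H$ ample and $E$ an effective Cartier divisor. Let $e$ be a local equation of $E$ and let $I$ be the ideal of $T$.

If $x$ is a local section of $I$, then $x^{1/p}$ is divisible by some $e^{1/p^j}$, while $x^{(p-1)/p}\in I$. Hence $I=\bigcup_je^{1/p^j}I$. Thus $I\otimes\mathcal L^m$ is the direct limit of the sheaves $I\otimes H_j$, where
$$H_j:=\mathcal L^{m-a/p^j}\otimes H^{1/p^j}.$$
For large $j$ the bundle $H_j$ is ample. Choose a model $Y_0$ on which it is defined, and let $I_0$ be the radical ideal of $T$ there. Serre vanishing gives
$$H^1(Y,I\otimes H_j)=\varinjlim_i H^1(Y_0,I_0\otimes H_j^{p^i})=0.$$
Therefore $H^1(Y,I\otimes\mathcal L^m)=0$. $\square$

## §3. Quotients by proper equivalence relations

Let $Z$ be an open subset of a projective variety $\bar Z$, and put $\partial:=\bar Z\setminus Z$. Let $R\subseteq Z\times Z$ be a closed equivalence relation whose projections to $Z$ are proper. We write $z\sim z'$ for $(z,z')\in R$. Let $L$ be a line bundle on $\bar Z$. Let $\theta:\mathrm{pr}_1^*L\to\mathrm{pr}_2^*L$ be an isomorphism over $R$ which satisfies the cocycle condition.

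**Theorem 3.1.** *Assume the following three conditions.*

**(a)** *The bundle $L$ is nef.*

**(b)** *If a morphism from a projective curve $C$ to $\bar Z\times\bar Z$ sends the generic point into $R$, then $\theta$ extends to an isomorphism over $C$.*

**(c)** *Let $Y\subseteq Z$ be closed and irreducible. If some point of $Y$ is equivalent to only finitely many points of $Y$, then $L$ is big on the closure $\bar Y$ of $Y$ in $\bar Z$.*

*Then the sheaf $Z/R$ is a quasi-projective variety, the map $Z\to Z/R$ is proper, and $L$ descends to an ample line bundle on $Z/R$.*

**Proof:** We divide the proof into five parts.

**Part I. Cusp forms.** Call a subset of $Z$ *saturated* if it is a union of equivalence classes. As the projections of $R$ are proper, each class is proper and the saturation of a closed set is closed. For the same reason, the closure of $R$ in $\bar Z\times\bar Z$ lies in $R\cup(\partial\times\partial)$.

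Let $T\subseteq Z$ be closed and saturated. A *cusp form* on $T$ is a section of some $L^m$, $m\ge1$, over $T\cup\partial$ which vanishes on $\partial$ and is $\theta$-invariant on $T$. We prove the following statement by noetherian induction on $T$.

**(E)** *If $T'\subseteq T$ is closed and saturated and $s$ is a cusp form on $T'$, then some positive power of $s$ extends to a cusp form on $T$.*

We may assume $T'\ne T$.

**Part II. A reduction.** Suppose $T=T_1\cup T_2$, with both $T_i\ne T$ closed and saturated. By induction, a power of $s|_{T'\cap T_1}$ extends to $T_1$. By Lemma 2.1 (a), the extension glues with the same power of $s$ to a cusp form on $T'\cup T_1$. Repeating this step with $T_2$ proves (E). So we may assume that $T$ has no such decomposition.

**Part III. A multisection.** Now $T$ is the saturation of an irreducible closed subset $Y$. Choose $Y$ of least possible dimension $d$. By Part II, no closed set of dimension less than $d$ has saturation $T$.

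Suppose every class in $T$ met $Y$ in a set of positive dimension. These intersections are proper, so they would all meet a hyperplane section of $\bar Y$. This contradicts the choice of $d$. Hence (c) applies, and $L$ is big on $\bar Y$. Let $E\subsetneq\bar Y$ be given by Lemma 2.2.

The projection $R\cap(Y\times Y)\to Y$ is proper and has a finite fibre. So there are $\delta\ge1$ and a dense open $Y^\circ\subseteq Y$ such that each point of $Y^\circ$ is equivalent to exactly $\delta$ points of $Y$. Let
$$Q:=\{(y_1,\dots,y_\delta)\in Y^\delta\mid y_1\in Y^\circ,\ \text{the } y_i \text{ are distinct and equivalent}\}.$$
This is a locally closed subset of $\bar Y^\delta$ of dimension $d$. Thus
$$D_0:=(Y\setminus Y^\circ)\cup\bigl(Y\cap(E\cup\mathrm{pr}_1(\bar Q\setminus Q))\bigr)$$
is closed in $Z$ and has dimension less than $d$.

Let $D$ be the union of $T'$ and the saturation of $D_0$. Then $D\ne T$. By induction we may replace $s$ by a power and assume that it is a cusp form on $D$, say a section of $L^m$. By Lemma 2.2, there is $t\in H^0(\bar Y,L^m)$ which equals $s$ on $\bar Y\cap(D\cup\partial)$.

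**Part IV. A norm.** The class of a point of $T\setminus D$ meets $Y$ in exactly $\delta$ points. For a point $z$ of $T\cup\partial$, define an element of the fibre of $L^{m\delta}$ at $z$ by
$$\nu(z):=s(z)^\delta\quad\text{if } z\in D\cup\partial,\qquad \nu(z):=\prod_{y\in Y,\ y\sim z}\theta_{y,z}(t(y))\quad\text{if } z\in T\setminus D.$$
These values are $\theta$-invariant and vanish on $\partial$. It remains to show that they come from a section.

Let $P$ be the normalization of the closure in $\bar Z\times\bar Q$ of
$$\{(z,y_1,\dots,y_\delta)\in(T\setminus D)\times Q\mid y_1\sim z\}.$$
Each $\theta_{y_i,z}$ is a rational section of a line bundle on $P$. Its divisor is zero. Indeed, otherwise it would have a zero or a pole on a general curve through a general point of a component of that divisor, contrary to (b). Hence $\prod_i\theta_{y_i,z}(t(y_i))$ is a regular section over $P$. We compute its value at a point above $(z,y_1,\dots,y_\delta)$.

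- If $z\in\partial$, then all $y_i$ lie in $\partial$, and the value is $0$.
- If $z\in D$, then all $y_i$ are equivalent to $z$ and lie in $D$, and the value is $s(z)^\delta$.
- If $z\in T\setminus D$, then $y_1\sim z$ and so $y_1\notin D_0$. Thus $(y_1,\dots,y_\delta)\in Q$, and the $y_i$ are exactly the points of $Y$ equivalent to $z$.

In each case the value is $\nu(z)$. Apply Lemma 2.1 (a) to $P\sqcup(D\cup\partial)\to T\cup\partial$. We get that $\nu$ is a cusp form on $T$ which extends $s^\delta$. This proves (E).

**Part V. The quotient.** The isomorphism $\theta$ trivializes $L$ on each class. So by (E), for every point $z$ there is a cusp form on $Z$ which is non-zero at $z$. If $z'\not\sim z$, we can also require it to vanish at $z'$.

Finitely many cusp forms of one weight therefore define a morphism $f:Z\to\mathbb P$ to a perfect projective space. Choose $f$ such that the closed subset $Z\times_{\mathbb P}Z\supseteq R$ is minimal. If it contained a pair $z\not\sim z'$, we could shrink it by passing to a Veronese embedding and adding a power of a cusp form that separates $z$ from $z'$. Hence $Z\times_{\mathbb P}Z=R$.

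Let $\tilde Z\subseteq\bar Z\times\mathbb P$ be the closure of the graph of $f$, with Stein factorization $\tilde Z\to\tilde Z'\to\mathbb P$. A fibre of $f$ is proper, and it is open in the corresponding fibre of $\tilde Z\to\mathbb P$. So it is a union of connected components of that fibre. It follows that $Z$ is the inverse image of an open subset $Z'\subseteq\tilde Z'$, and $Z\to Z'$ is proper and surjective.

The relation $R':=Z'\times_{\mathbb P}Z'$ is the image of $R$. It is thus proper and quasi-finite over $Z'$, hence finite. In characteristic $p$, a finite set-theoretic equivalence relation on a scheme of finite type has a geometric quotient which is an algebraic space, and the quotient map is finite [9, Thm. 6]. Apply this to a model of $Z'\to\mathbb P$. The quotient is separated and quasi-finite over projective space. By Zariski's main theorem it is a quasi-projective scheme, and $\mathcal O(1)$ is ample on it.

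Let $X'$ be its perfection. Then $Z\to X'$ is proper and surjective, and $Z\times_{X'}Z=R$. So $X'=Z/R$. Since the sections defining $f$ are $\theta$-invariant, $\mathcal O(1)$ is a power of the descent of $L$. $\square$

## §4. Heights of lattices over curves

Pull back by $\sigma$ raises line bundles to the $p$-th power, and $F$ identifies the $F$-lattices $\sigma^*\Lambda$ and $F\Lambda$. Over any base we therefore have
$$\lambda(\Lambda')\simeq\lambda(\Lambda)\otimes[\Lambda:\Lambda']^{p-1},\qquad \lambda(F\Lambda)\simeq\lambda(\Lambda)^p,\qquad\lambda(p\Lambda)\simeq\lambda(\Lambda).\tag{1}$$
In particular, $[\Lambda:p\Lambda]^{p-1}$ is trivial.

Let $C$ be a projective curve with function field $K$. Let $N$ be the isocrystal of an $F$-lattice over $C$. The *height* of a lattice $\Lambda$ in $N$ is
$$h(\Lambda):=\deg\lambda(\Lambda).$$

Bounded families of lattices are parametrized by projective varieties [1, Thm. 1.1]. So each lattice in $N_K$ extends uniquely to a lattice in $N$. Extension preserves inclusions, because $W(R)[1/p]\cap W(K)=W(R)$ for each non-empty affine open $\mathrm{Spec}\,R$ of $C$. Let $\Lambda\vee\Lambda'$ and $\Lambda\wedge\Lambda'$ be the extensions of $\Lambda_K+\Lambda'_K$ and $\Lambda_K\cap\Lambda'_K$.

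**Proposition 4.1.** *Let $\Lambda$ and $\Lambda'$ be lattices in $N$.*

**(a)** *We have $h(\Lambda)\ge0$.*

**(b)** *We have $h(\Lambda\vee\Lambda')+h(\Lambda\wedge\Lambda')\le h(\Lambda)+h(\Lambda')$.*

**(c)** *Suppose $N$ has a perfect alternating pairing with $\langle Fx,Fy\rangle=p\,\sigma\langle x,y\rangle$. Then the dual lattice satisfies $h(\Lambda^\perp)=h(\Lambda)$.*

**Proof:** We prove (a). Choose $c$ with $p^c\Lambda\subseteq F\Lambda\subseteq p^{-c}\Lambda$. Choose an effective divisor $\Delta$ such that $(\Lambda/p\Lambda)(\Delta)$ is globally generated.

For $m\ge1$, the lattice $\Lambda'':=p^{cm}F^m\Lambda$ lies between $p^{2cm}\Lambda$ and $\Lambda$. The lattices $\Gamma_j:=\Lambda''\vee p^j\Lambda$, for $0\le j\le2cm$, decrease from $\Lambda$ to $\Lambda''$. Each $\Gamma_j/\Gamma_{j+1}$ is a vector bundle which receives a generically surjective map from $p^j\Lambda/p^{j+1}\Lambda\simeq\Lambda/p\Lambda$. Its degree is therefore at least $-\mathrm{rk}(N)\deg\Delta$. From (1) we get
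$$(p^m-1)h(\Lambda)=(p-1)\deg[\Lambda:\Lambda'']\ge-2cm(p-1)\,\mathrm{rk}(N)\deg\Delta.$$
The right side is linear in $m$. Letting $m\to\infty$ gives (a).

We prove (b). By (1), it is equivalent to
$$\deg[\Lambda:\Lambda\wedge\Lambda']\le\deg[\Lambda\vee\Lambda':\Lambda'].$$
Now put $\Gamma_j:=(\Lambda\wedge\Lambda')\vee p^j\Lambda$ for $j\ge0$. The maps of vector bundles
$$\Gamma_j/\Gamma_{j+1}\to(\Gamma_j\vee\Lambda')/(\Gamma_{j+1}\vee\Lambda')$$
are generic isomorphisms, so the degree of each target is at least that of its source. Summing over $j$ gives the inequality.

We prove (c). If $p\Lambda\subseteq\Lambda'\subseteq\Lambda$, then $\Lambda'^\perp/\Lambda^\perp$ is the dual of $\Lambda/\Lambda'$. Hence $\deg[\Lambda^\perp:\Lambda'^\perp]=\deg[\Lambda:\Lambda']$. Any two lattices are joined by a chain of such steps and their inverses, so this equality always holds. Finally, $F(\Lambda^\perp)=p(F\Lambda)^\perp$, and the factor $p$ does not affect degrees. $\square$

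**Corollary 4.2.** *Suppose $N$ has rank $2g$ and contains a lattice $M$ with $pM\subseteq FM\subseteq M$. Suppose $p^aM\subseteq\Lambda\subseteq p^{-a}M$. Let $\Lambda^+$ be the extension of the smallest lattice in $N_K$ which contains $\Lambda_K$ and is stable under $F$ and $pF^{-1}$. Then*
$$h(\Lambda^+)\le(p+2)^{4ag}\,h(\Lambda).$$

**Proof:** By Proposition 4.1 (a), (b) and by (1), the operation $\Lambda\mapsto\Lambda\vee F\Lambda\vee pF^{-1}\Lambda$ multiplies the height by at most $1+p+p^{-1}$. It keeps the lattice between $p^aM$ and $p^{-a}M$. So it reaches $\Lambda^+$ after at most $4ag$ steps. $\square$

We call $\Lambda_K^+$ the *Dieudonné hull* of $\Lambda_K$. The same definition applies over any perfect field.

## §5. Lattices over toroidal compactifications

Let $\bar{\mathcal A}_g$ be the perfect special fibre of a smooth projective toroidal compactification over $W(k)$ [3, Chs. IV and V]. Let $\omega$ be its Hodge line bundle. A power of $\omega$ is globally generated and embeds $\mathcal A_g$ [3, Ch. V, Sect. 2]. So $\omega$ is nef, and it is big on every irreducible closed subvariety that meets $\mathcal A_g$.

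The next proposition collects known facts in the form we need. For extensions of shtukas to the boundary in greater generality, see [12].

**Proposition 5.1.** *The Dieudonné module $M$ extends to an $F$-lattice over $\bar{\mathcal A}_g$ with the following two properties.*

**(a)** *We have $pM\subseteq FM\subseteq M$ and $\lambda(M)\simeq\omega^p$.*

**(b)** *Let $C$ be a projective curve. For $i=1,2$, let $c_i:C\to\bar{\mathcal A}_{g_i}$ send the generic point into $\mathcal A_{g_i}$. The map of isocrystals induced by a homomorphism between the two generic abelian varieties extends over $C$. The polarization pairing extends to a perfect pairing on $c_i^*M[1/p]$.*

**Proof:** The Dieudonné crystal of $A$ extends to a locally free logarithmic Dieudonné crystal with nilpotent residues. Its Hodge subbundle is the bundle of invariant differentials of the semi-abelian scheme, and the Frobenius pull back of this subbundle is the kernel of $F$ mod $p$. See [11, Subsect. 1.3] and [3, Ch. VI].

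Take local coordinates $t_j$ over $W(k)$ adapted to the boundary, and the Frobenius lift $t_j\mapsto t_j^p$. This lift maps the chart's coordinate ring to the Witt vectors of the perfection, sending $t_j$ to its Teichmüller lift. We pull back the crystal along this map. The logarithmic connection glues the results on different charts. This defines $M$, compatibly with pull back to curves.

The description of the kernel of $F$ gives $[FM:pM]\simeq[M:pM]^p\otimes\omega^{-p}$. As $[M:pM]^{p-1}$ is trivial, (a) follows.

For (b), descend the data to a model of $C$. The homomorphism gives a morphism of convergent $F$-isocrystals on a dense open subset. Restriction from overconvergent to convergent $F$-isocrystals is fully faithful [6, Thm. 1.1]. So is restriction from convergent logarithmic isocrystals with nilpotent residues to overconvergent isocrystals [7, Thm. 6.4.5]. Thus the morphism extends. The same argument applies to the isomorphism with the twisted dual given by the polarization, and to its inverse. $\square$

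Let $\mathrm{Gr}_{g,a}\to\bar{\mathcal A}_g$ classify $r$-tuples of lattices $\Lambda_i$ between $p^aM$ and $p^{-a}M$. It is projective, and $\bigotimes_i[M:\Lambda_i]$ is relatively ample [1, Thms. 1.1 and 8.3]. From (1) and Proposition 4.1 (a) we get:

**Corollary 5.2.** *The line bundle $\bigotimes_i\lambda(\Lambda_i)$ on $\mathrm{Gr}_{g,a}$ is nef, and it is ample relative to $\bar{\mathcal A}_g$.*

## §6. A proper presentation of $X$

Let $Z_\infty:=S\times_{\mathrm{Igs}}X$. It classifies pairs $(x,y)$, where $x$ is in $S$ and $y$ is a $\mathcal P$-shtuka bounded by $\Omega$ inside the $G$-isocrystal of $x$. Thus $Z_\infty$ is closed in the twist of $\mathrm{Fl}_{\mathcal P}$ by the $L^+\mathcal G$-torsor on $S$.

Write $\mathrm{Fl}_{\mathcal P}$ as an increasing union of $L^+\mathcal G$-stable projective varieties $\mathrm{Fl}_m$. Let $Z_m\subseteq Z_\infty$ be the corresponding closed parts.

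The lattices $V_i$ map $\mathrm{Fl}_m$ to a product of affine Grassmannians of $V$. This map is proper, and it has finite fibres by the choice of the $V_i$. So it is finite. The torsor on $S$ is étale locally trivial, and $S\to\mathcal A_g$ is finite. Hence, for some $a$ depending on $m$, the space $Z_m$ is a variety finite over $\mathrm{Gr}_{g,a}|_{\mathcal A_g}$. It is proper over $S$.

**Proposition 6.1.** *For large $m$, put $Z:=Z_m$ and $R:=Z\times_XZ$. Then $Z\to X$ is a $v$-cover, and $R$ is a closed subvariety of $Z\times Z$ whose projections are proper. In particular, $X=Z/R$.*

**Proof:** We first show that $Z_{m'}\times_XZ_m\to Z_{m'}$ is proper for all $m$ and $m'$. By 1.2.1 (i), to lift $(x,y)$ is to give a $\mathcal G$-shtuka $y_0$ inside the $G$-isocrystal of $x$ such that $y_0$ is bounded by $\Omega_0$ and $y$ lies in $\mathrm{Fl}_m$ relative to $y_0$. These conditions define a closed and bounded part of a twist of $\mathrm{Fl}_{\mathcal G}$. This gives properness.

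Next we show that, for a suitable $m$, these maps are surjective for all $m'$. Only finitely many $\sigma$-conjugacy classes meet $\Omega_0$. Represent them by elements $b\in\Omega_0(k)$, and let $J_b\subseteq G(\breve{\mathbb Q}_p)$ be the $\sigma$-centralizer of $b$. By the finiteness theorem of Rapoport and Zink [15], there is a bounded set $\Xi_b$ with
$$\{u\in G(\breve{\mathbb Q}_p)\mid u^{-1}b\sigma(u)\in\Omega(k)\}\subseteq J_b\,\Xi_b.$$
Choose $m$ such that $\mathrm{Fl}_m$ contains the images of all the $\Xi_b$.

Let $(x,y)$ be a point of $Z_\infty$. Identify its $G$-isocrystal with that of some $b$. Then $y$ is represented by $j\xi$, with $j\in J_b$ and $\xi\in\Xi_b$. The $\mathcal G$-shtuka $y_0$ represented by $j$ is a lift as required.

Proper surjections are $v$-covers, and so is $Z_\infty\to X$. Hence $Z\to X$ is a $v$-cover.

By Lemma 2.1 (b), it remains to show that the image in $X$ of a point $(x,y)$ of $Z$ has only the trivial automorphism. By 1.2.1 (iii), an automorphism gives a $p$-quasi-isogeny $u$ of $A_x$ with $u(\Lambda_1)=\Lambda_1$. Its characteristic polynomial is then integral at every prime, and its determinant is a unit. So $u$ preserves the polarization exactly. By the positivity of the Rosati involution and Kronecker's theorem, $u$ has finite order. It acts trivially on $A_x[n]$ and $n\ge3$, so $u=1$.

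As $\rho$ is faithful, the automorphism is trivial on the $G$-isocrystal, and hence on $y$. Its component in $\mathrm{Igs}$ then defines an automorphism of the point $x$ of the variety $S$. So that component is trivial too. $\square$

By Zariski's main theorem, $Z$ is the part over $\mathcal A_g$ of a variety $\bar Z$ which is finite over $\mathrm{Gr}_{g,a}$. Thus $\bar Z$ is projective. The lattices $\Lambda_i$ and the bundle $L$ extend to $\bar Z$. Since $L|_Z$ comes from $X$, it has a descent datum $\theta$ over $R$.

## §7. Proof of Basic Theorem A

We check the three conditions of Theorem 3.1. The third one needs the following rigidity lemma.

**Lemma 7.1.** *Let $C$ be an affine curve and let $(x,y)\in Z(C)$. Suppose there is a $p$-quasi-isogeny from $A_x$ to a constant abelian scheme under which all the $\Lambda_i$ become constant lattices. Then $C\to X$ is constant.*

**Proof:** We use the fact that morphisms between constant isocrystals over $C$ are constant. It follows from the Dieudonné–Manin classification over an algebraic closure of the function field.

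The quasi-isogeny identifies the isocrystal of $A_x$ with a constant one. The group $G$ is the pointwise stabilizer in $\mathrm{GL}(V)$ of finitely many tensors. They define $F$-invariant tensors of this isocrystal, and these are constant by the fact above. Thus the $G$-isocrystal of $x$ is constant, compatibly with our identification. Then $y$ is a map $C\to\mathrm{Fl}_{\mathcal P}$. It is constant, because the $\Lambda_i$ are constant and determine it up to finitely many choices.

Fix a point $c$ of $C$. Let $y_0$ be the constant $\mathcal G$-shtuka given by the fibre of $x$ at $c$. By 1.2.1 (i), the image of $x$ in $\mathrm{Igs}(C)$ together with $y_0$ defines $x'\in S(C)$. By 1.2.1 (ii) and (iii), there is a $p$-quasi-isogeny from $A_{x'}$ to $A_{x(c)}\times C$ which identifies the Dieudonné modules. It is therefore an isomorphism.

Polarizations and level structures on a constant abelian scheme over $C$ are constant. As $S\to\mathcal A_g$ is finite, $x'$ is constant. The isomorphism between the constant $G$-isocrystals of $x$ and $x'$ is constant as well. So $(x,y)$ is isomorphic in $X(C)$ to a constant point. $\square$

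**Proposition 7.2.** *Condition (c) of Theorem 3.1 holds for $(\bar Z,Z,R,L)$.*

**Proof:** Let $Y$ be as in that condition. We may assume that $d:=\dim Y\ge1$. By semicontinuity, the points of $Y$ whose class meets $Y$ in a finite set form a dense open subset $Y^\circ$.

**Part I. A second family of abelian varieties.** Let $K$ be the function field of $Y$, which is perfect. The Dieudonné hull of $\Lambda_{1,K}$ is the Dieudonné module of an abelian variety $A^+$ that is $p$-quasi-isogenous to $A_K$. By Zarhin's trick [19],
$$B:=(A^+\times(A^+)^\vee)^4$$
has a principal polarization. It acquires a level $n$ structure over a finite extension $K'$ of $K$.

The polarization of $A$ identifies the isocrystal of $B$ with $M_K[1/p]^{\oplus8}$. The Dieudonné module of $B$ is then $(\Lambda_{1,K}^+\oplus(\Lambda_{1,K}^{+})^\perp)^{\oplus4}$. So $B$ and the lattices $\Lambda_i^{\oplus8}$ define a $K'$-valued point of $\mathrm{Gr}_{8g,a'}$ for some $a'$.

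Choose an irreducible projective variety $Y'$ with function field $K'$ on which these data define morphisms
$$\bar Y\longleftarrow Y'\xrightarrow{\ \psi\ }\mathrm{Gr}_{8g,a'}.$$
Choose a dense open $U\subseteq Y'$, mapping quasi-finitely into $Y^\circ$, over which $A^+$, $B$ and the quasi-isogeny extend. The hull is formed by finitely many sums of lattices. After shrinking $U$, we may therefore assume that the Dieudonné module of $A^+$ is the hull of $\Lambda_1$ at every scheme-theoretic point of $U$.

**Part II. The map $\psi$ is generically finite.** Otherwise $\psi$ is constant on some affine curve $C$ which maps non-trivially to $U$. Then $B$ and the $\Lambda_i^{\oplus8}$ are constant over $C$. Endomorphisms of a constant abelian scheme are constant, so the factor $A^+$ and the $\Lambda_i$ are constant too. By Lemma 7.1, all points of the image of $C$ in $Y^\circ$ are equivalent. This contradicts the definition of $Y^\circ$.

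**Part III. Comparison of degrees.** Let $\omega'$ and $L'$ be the pull backs under $\psi$ of $\omega$ and of the bundle of Corollary 5.2. Both are nef. Let $e$ be the dimension of the image of $Y'$ in $\bar{\mathcal A}_{8g}$. Part II and relative ampleness give $\omega'^e\cdot L'^{d-e}>0$. Thus $\omega'\otimes L'$ is big.

Let $C\to Y'$ be a morphism from a projective curve whose image meets $U$. By Proposition 5.1 (b), the identification of the isocrystal of $B$ with $M[1/p]^{\oplus8}$ extends over $C$. Lattices over $C$ are determined by their generic fibres. Hence $\deg_CL'=8\deg_CL$. Moreover, Propositions 5.1 and 4.1 and Corollary 4.2 give
$$p\deg_C\omega'=4h(\Lambda_1^+)+4h((\Lambda_1^{+})^\perp)=8h(\Lambda_1^+)\le8(p+2)^{4ag}\deg_CL.\tag{2}$$

Fix an ample class $H$ on $Y'$. By (2) and Kodaira's lemma for $\omega'\otimes L'$, there is $\varepsilon>0$ such that $L\cdot C\ge\varepsilon H\cdot C$ for every irreducible curve $C$ not contained in a fixed proper closed subset of $Y'$.

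For rational $t>0$ the class $L+tH$ is ample. Taking general complete intersections of its multiples, we get
$$L\cdot(L+tH)^{d-1}\ge\varepsilon\,H\cdot(L+tH)^{d-1}.\tag{3}$$
Let $\nu$ be the largest integer with $L^\nu\cdot H^{d-\nu}>0$. Suppose $\nu<d$. As $t\to0$, the left side of (3) is $O(t^{d-\nu})$, while the right side is at least a positive multiple of $t^{d-1-\nu}$. This is impossible. So $L^d>0$, and $L$ is big on $Y'$ and on $\bar Y$. $\square$

### 7.1. End of the proof

Condition (a) of Theorem 3.1 follows from Corollary 5.2. Condition (c) is Proposition 7.2.

We check condition (b). Let $C\to\bar Z\times\bar Z$ be as in that condition. At the generic point of $C$, the map $\theta$ is induced by an isomorphism of isocrystals which matches the two tuples $(\Lambda_i)$. By 1.2.1 (iii), this isomorphism comes from a quasi-isogeny. By Proposition 5.1 (b), it and its inverse extend over $C$. The extension matches the two tuples of lattices, since it does so generically. Hence $\theta$ extends to an isomorphism over $C$.

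By Theorem 3.1 and Proposition 6.1, $X=Z/R$ is a quasi-projective variety and $L$ is ample on it. If $S$ is proper, then so is $Z$. In that case $X$ is proper and therefore projective. $\square$

## §8. Applications to stratifications

### 8.1. The strata

Put $P:=L^+\mathcal P$. Let $\bar P$ be the maximal reductive quotient of the special fibre of $\mathcal P$. For a double coset $PwP\subseteq\Omega$, let
$$P_w:=\{v\in P\mid w\sigma(v)w^{-1}\in P\}.$$
The part of $\mathrm{Sht}_{\mathcal P,\Omega}$ defined by $PwP$ is $[Pw/P_w]$. Here $v$ sends $uw$ to $vu(w\sigma(v)w^{-1})^{-1}w$.

Let $E_w$ be the image of $P_w$ in $\bar P\times\bar P$ under $v\mapsto(v,w\sigma(v)w^{-1})$. It is the zip group of a zip datum of Frobenius type, and reduction gives a map $[Pw/P_w]\to[\bar P/E_w]$ (see [16]).

The action of $E_w$ on $\bar P$ has finitely many orbits, and its reduced stabilizers have unipotent identity components. For the actions attached to Shimura $F$-crystals this is due to Vasiu [17, Basic Theorems A and C]. The general case is in [14, Sects. 7 and 8]. The *Ekedahl–Kottwitz–Oort–Rapoport strata* of $X$ are the inverse images of these orbits. They are locally closed and finite in number.

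### 8.2. Proof of Basic Theorem B

The line bundle $b\mapsto\bigotimes_i[V_i:b\sigma(V_i)]$ on $LG$ is equivariant for left and right multiplication by $P$, and it induces $L$. Left equivariance trivializes it on $Pw$. In this trivialization $P_w$ acts through a character $\chi$.

The kernel of $P_w\to E_w$ is pro-unipotent, so $\chi$ factors through $E_w$. By Subsection 8.1, $\chi$ has finite order on each stabilizer. Hence a positive power of $L$ is trivial on each stratum. By Basic Theorem A this power is ample. A variety with ample structure sheaf is quasi-affine. $\square$
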